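\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\A{{\bf A}}
\def\cH{\mathscr{H}}
\def\cY{\mathscr{Y}}
\def\lra{\longrightarrow}
\def\isom{\simeq}
\def\setminus{\smallsetminus}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}

\title[Double solids and sums of five squares]{Cycles on double solids and a positive polynomial in three variables that is not a sum of five squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general positive real polynomial in three variables, of even degree at least 10, is not a sum of five squares of rational functions, and we give an explicit example. The Pythagoras number of $\R(x_1,x_2,x_3)$ is therefore at least~6; the classical lower bound, due to Cassels, Ellison, and Pfister, is~5. The obstruction is a 2-torsion invariant of real algebraic cycles. We show that it must vanish by studying codimension 2 cycles on families of complex double solids.
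\end{abstract}

\maketitle

\section{Introduction}

Hilbert's 17th problem was solved by Artin, who proved in \cite{art} that a nonnegative real polynomial in $n$ variables is a sum of squares of rational functions, but the number of squares required is much less well understood. The least number that always suffices is the Pythagoras number $p_n$ of the field $\R(x_1,\dots,x_n)$, and its determination is known as Pfister's problem (see \cite[Chapter~7]{pfb}). Pfister proved $p_n\le 2^n$ in \cite{pfi}, Cassels proved $p_{n+1}\ge p_n+1$ in \cite{cas}, and Cassels, Ellison, and Pfister showed in \cite{cep} that $p_2=4$. Their results give $p_n\ge n+2$ for $n\ge2$ and, as far as we know, it has remained open since 1971 whether five squares always suffice in three variables. The main result of this article is that they do not (Theorem~\ref{main}). We write down an example of degree 10 (Corollary~\ref{explicit}) and obtain $p_3\ge 6$, hence $p_n\ge n+3$ for all $n\ge3$ (Corollary~\ref{pyth}). We do not address the upper bound.

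Writing a polynomial $f$ as a sum of five squares amounts to giving a real rational section of the quadric bundle $y_1^2+\dots+y_5^2=f(x)$ over $\A^3$. Such a section is a cycle of codimension~4 in a sevenfold. Its ordinary cohomology class is zero, but its class in equivariant cohomology for complex conjugation is not, because the section meets the real locus of a general real fiber exactly once. Over~$\C$, the cycles and the cohomology of this sevenfold come from those of the double solid $z^2=f(x)$ (Lemma~\ref{susp}).

When $f$ is very general, the section spreads out over an \'etale cover of an open subset of the space of all polynomials. We prove that, over any such cover, the integral class of a codimension 2 cycle on the family of double solids comes from the base (Theorem~\ref{integral}). This is strong enough to control the equivariant class as well, and it yields the contradiction (Proposition~\ref{nosection}).

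There is a close precedent in two variables: Colliot-Th\'el\`ene deduced in \cite{ct} the equality $p_2=4$ from the Noether--Lefschetz theorem for double planes. Further links between sums of squares and algebraic cycles were found by Benoist in \cite{ben} and by Benoist and Wittenberg in \cite{bw}. The analog for threefolds of the Noether--Lefschetz theorem was proposed by Griffiths and Harris in \cite{gh}. Green and Voisin proved that the Abel--Jacobi map of a very general hypersurface of degree at least 6 in $\P^4$ has torsion image (\cite{gre}, \cite[Chapter~7]{voi}). Since our invariant has order 2, a statement up to torsion is not enough.

Our proof uses the infinitesimal argument of Green and Voisin, in the form given to it by Nori in \cite{nor}, to get vanishing with rational coefficients. To remove the torsion, we borrow an idea from the work of Bloch and Esnault on the coniveau filtration (\cite{be}): a single degeneration imposes a linear condition on a torsion class, and the monodromy group turns it into enough conditions to make the class vanish. They use ordinary reduction modulo a prime. We use instead a 3-dimensional torus in a complex degeneration, in the spirit of Gabber's appendix to \cite{gab}.

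Section~\ref{sec2} contains background on double solids and cycle classes. In Section~\ref{sec3}, we construct the torus and show that its monodromy orbit generates the homology. The vanishing theorem for complex cycles is proved in Section~\ref{sec4} and applied to sums of squares in Section~\ref{sec5}. Two standard computations, on the weight filtration and on Jacobian rings, are carried out in Appendices~\ref{appA} and~\ref{appB}.

\medskip
\noindent{\bf Notation.} We fix an integer $d\ge5$ and write $x=(x_1,x_2,x_3)$. The cohomology of a real or complex variety is the singular cohomology of its set of complex points, with coefficients in $\Z$ unless others are indicated. We set $G:=\Gal(\C/\R)$ and denote Borel equivariant cohomology by $H^\bullet_G$.

\section{Double solids and reduced cycle classes}\label{sec2}

This section sets up the families and the cohomology classes that we will use.

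\subsection{Double solids and their monodromy}\label{sec21}

Let $P$ be the affine space of polynomials $f(x)$ of degree at most $2d$, and let $F(x_0,x)$ be the homogenization of $f$ in degree $2d$. Let $B\subset P$ be the open subset, defined over $\Q$, where the surface $\{F=0\}\subset\P^3$ is smooth and transverse to the plane $\{x_0=0\}$. For $f\in B$, the {\em double solid}
$$\overline Y_f:=\{z^2=F\}\subset \P(1,1,1,1,d)$$
is a smooth projective threefold, and its affine part
$$Y_f:=\{z^2=f(x)\}\subset\A^4$$
is the complement of a smooth surface. The $Y_f$ therefore form a differentiable fiber bundle over $B$.

One of the fibers is the Milnor fiber of the quasi-homogeneous isolated singularity $z^2-x_1^{2d}-x_2^{2d}-x_3^{2d}$. One can morsify this singularity by adding a linear form in $x$, and the smooth level sets of the morsification belong to our family. Picard--Lefschetz theory (\cite[Chapters~1--3]{agv}) then gives, for every $f\in B$, the following facts:
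\begin{itemize}
\item $Y_f$ has the homotopy type of a bouquet of 3-spheres;
\item $H_3(Y_f)$ is generated by a set of classes, the {\em vanishing cycles,} any two of which are conjugate up to sign under $\pi_1(B,f)$;
\item for each vanishing cycle $\delta$, the transvection $\alpha\mapsto\alpha+(\alpha\cdot\delta)\delta$ is the monodromy of an element of $\pi_1(B,f)$.
\end{itemize}

Let $T$ be a connected complex variety with an \'etale morphism $T\to B$, which we write $t\mapsto f_t$. We set $Y_t:=Y_{f_t}$ and
$$\cY_T:=\{z^2=f_t(x)\}\subset M_T:=\A^4\times T.$$
Let $\cH$ be the local system of free abelian groups $H^3(Y_t)$ on $T$. The pair $(\A^4,Y_t)$ has cohomology only in degree 4. For any abelian group $\Lambda$, the Leray spectral sequence thus gives
\begin{equation}\label{leray}
H^j(M_T,\cY_T;\Lambda)\isom H^{j-4}(T,\cH\otimes\Lambda).
\end{equation}

\subsection{Reduced cycle classes and their suspensions}\label{sec22}

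Let $M$ be a smooth complex variety, let $Y\subset M$ be a smooth hypersurface, and let
$$\partial\colon H^j(Y)\lra H^{j+1}(M,Y)$$
be the coboundary map. If $Z$ is an algebraic cycle of codimension $c$ on $Y$, we call $\partial[Z]\in H^{2c+1}(M,Y)$ its {\em reduced class.} It vanishes exactly when $[Z]$ extends to~$M$. The next lemma is a simple form of the Thom--Sebastiani theorem, or of Kn\"orrer periodicity.

\begin{lemm}\label{susp}
Assume that $Y$ is the zero scheme of a regular function $\phi$ on $M$, and set
$$Y':=\{\phi+uv=0\}\subset M':=M\times\A^2.$$
Then $Y'$ is smooth and there are isomorphisms $H^j(M,Y)\isom H^{j+2}(M',Y')$. Under them, the reduced class of any cycle of codimension $c+1$ on $Y'$ corresponds to the reduced class of a cycle of codimension $c$ on $Y$.
\end{lemm}

\begin{proof}
Since $Y$ is smooth, $Y'$ is smooth and meets $D:=\{u=0\}\isom M\times\A^1$ transversely, along $Y\times\A^1$. Moreover, $Y'\setminus D$ is the graph of the function $v=-\phi/u$ on $M\times\C^\times$, hence $H^\bullet(M'\setminus D,Y'\setminus D)=0$. The Gysin map
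$$H^j(M,Y)=H^j(D,Y'\cap D)\lra H^{j+2}(M',Y')$$
is therefore bijective. It commutes with $\partial$ up to sign.

In the exact sequence
$$\CH^c(Y)=\CH^c(Y\times\A^1)\lra\CH^{c+1}(Y')\lra\CH^{c+1}(M\times\C^\times)\lra0,$$
the last group is generated by pullbacks from $M$. Any element of the middle group is thus the sum of an element that comes from $\CH^c(Y)$ and of a pullback from~$M$. The latter extends to $M'$, so its reduced class is zero.
\end{proof}

\section{A torus in a double solid}\label{sec3}

We fix in this section a dense Zariski open subset $B^0\subset B$.

\subsection{The cycles $\gamma$ and $\Sigma$}\label{sec31}

Let $h\in P$ be a real polynomial whose homogenization is positive definite, and consider the polynomials
$$b_s:=(x_1x_2x_3)^2-s\,h(x),\qquad s\in\C.$$
Such polynomials $h$ are Zariski dense in $P$, so we may choose $h$ with $b_1\in B^0$. We then choose $\varepsilon>0$ such that
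\begin{itemize}
\item $b_s\in B^0$ whenever $0<|s|<\varepsilon$;
\item $\varepsilon|h(x)|<1$ whenever $|x_1|,|x_2|,|x_3|\le1$.
\end{itemize}
When $0<|x_i|\le1$ for all $i$ and $|s|<\varepsilon|x_1x_2x_3|^2$, the principal branch of the square root defines a function
\begin{equation}\label{root}
r(x,s):=x_1x_2x_3\sqrt{1-\frac{s\,h(x)}{(x_1x_2x_3)^2}}
\end{equation}
whose square is $b_s(x)$.

Fix a real number $s_0\in(0,\varepsilon)$ and set $b:=b_{s_0}$. The threefold $Y_b$ contains the torus
$$\gamma:=\{(x,r(x,s_0))\mid |x_1|=|x_2|=|x_3|=1\}$$
and the set
$$\Sigma:=\{(x,z)\in Y_b(\R)\mid x_1,x_2,x_3>0\}.$$

\begin{lemm}\label{dual}
The set $\Sigma$ is a compact orientable $3$-manifold without boundary, and $\gamma\cdot\Sigma=\pm1$.
\end{lemm}

\begin{proof}
On $\R^3$, the polynomial $b$ is negative along the coordinate planes and, since $2d>6$, outside a large ball. It follows that $\Sigma$ is a compact union of components of the smooth hypersurface $Y_b(\R)\subset\R^4$, which is oriented by the gradient of its equation. The only point of $\gamma\cap\Sigma$ lies over $x=(1,1,1)$. At that point, one has $z\ne0$, so the $x_i$ are local coordinates on $Y_b$. The tangent spaces to $\Sigma$ and $\gamma$ are $\R^3$ and $\sqrt{-1}\,\R^3$, which are transverse.
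\end{proof}

\subsection{The monodromy orbit of $\gamma$}

\begin{prop}\label{orbit}
The orbit of $\gamma$ under $\pi_1(B^0,b)$ generates the group $H_3(Y_b)$.
\end{prop}

\begin{proof}
Since $\pi_1(B^0,b)\to\pi_1(B,b)$ is surjective, the subgroup $L$ generated by this orbit is stable under the whole monodromy group. Applying transvections to $\gamma$, we see that $L$ contains $(\gamma\cdot\delta)\delta$ for every vanishing cycle $\delta$. Vanishing cycles being conjugate up to sign, $L$ contains $(\gamma\cdot\delta)\delta'$ for all vanishing cycles $\delta$ and $\delta'$.

The class of $\Sigma$ is an integral combination of vanishing cycles. By Lemma~\ref{dual}, the integers $\gamma\cdot\delta$ therefore have greatest common divisor 1. Hence $L$ contains every~$\delta'$.
\end{proof}

\begin{coro}\label{low}
For any connected variety $T$ \'etale over $B$, one has $H^j(M_T,\cY_T)=0$ for all $j\le4$.
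\end{coro}

\begin{proof}
By~\eqref{leray}, we must prove $H^0(T,\cH)=0$. The image of $\pi_1(T)$ has finite index in $\pi_1(B)$. A section of $\cH$ thus defines a linear form $\lambda\colon H_3(Y_b)\to\Z$ which is invariant under some power of each transvection, so that $(\alpha\cdot\delta)\lambda(\delta)=0$ for all classes $\alpha$ and all vanishing cycles $\delta$. We just saw that some vanishing cycle lies outside the kernel of the intersection form; by conjugacy, they all do. Therefore, $\lambda$ vanishes on all vanishing cycles and $\lambda=0$.
\end{proof}

\section{Codimension 2 cycles on families of double solids}\label{sec4}

Let $T$ be a connected complex variety \'etale over $B$ and let $Z$ be a cycle of codimension 2 on $\cY_T$, with support $|Z|$.

\subsection{Rational classes}

We first run the Green--Voisin argument for double solids. This is where the assumption $d\ge5$ is needed.

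\begin{prop}\label{rational}
After replacing $T$ with a dense open subset, the class of $Z$ in $H^4(\cY_T,\Q)$ vanishes.
\end{prop}

\begin{proof}
Let $\pi\colon\cY_T\to\A^3\times T$ be the double covering, with involution $\iota$. One has $[Z]+\iota^*[Z]=\pi^*[\pi_*Z]$. Since $\CH^2(\A^3\times T)=\CH^2(T)$, this class vanishes after shrinking $T$. We may also assume that $T$ is affine.

Let $\overline\cY\to T$ be the family of projective double solids and let $\overline Z$ be the closure of~$Z$. We denote by an exponent $-$ the anti-invariant part for $\iota$. The de Rham class of $\overline Z-\iota^*\overline Z$ comes from ${\bf H}^4(\overline\cY,\Omega_{\overline\cY}^{\ge2})^-$. It is therefore enough to prove
\begin{equation}\label{hodge}
H^{4-p}(\overline\cY,\Omega^p_{\overline\cY})^-=0\qquad\text{for } p\in\{2,3,4\}.
\end{equation}

Filter $\Omega^p_{\overline\cY}$ with graded pieces $\Omega^i_T\otimes\Omega^{p-i}_{\overline\cY/T}$. The anti-invariant cohomology of a smooth double solid is concentrated in degree 3; let $\cH^{3-q,q}$ be the corresponding Hodge bundles on $T$. Since $T$ is affine, only $i=1$ contributes to the group in~\eqref{hodge}, and the spectral sequence of the filtration shows that this group vanishes if the complex
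\begin{equation}\label{ivhs}
\cH^{p,3-p}\lra\Omega^1_T\otimes\cH^{p-1,4-p}\lra\Omega^2_T\otimes\cH^{p-2,5-p},
\end{equation}
given by the infinitesimal variation of Hodge structure, is exact in the middle. It suffices to check this on the fiber at each point $t\in T$.

Let $S:=\C[x_0,\dots,x_3]$ and let $R$ be the Jacobian ring of the homogenization of~$f_t$. The tangent space to $T$ at $t$ is $S_{2d}$. By the residue description of the cohomology of weighted hypersurfaces (\cite{ste,tu}), one has $\cH_t^{3-q,q}\isom R_{(2q+1)d-4}$, and the infinitesimal variation is given, up to nonzero constants, by multiplication. By Poincar\'e duality, the dual of~\eqref{ivhs} at $t$ is the Koszul complex
$$\textstyle\bigwedge^2S_{2d}\otimes R_a\lra S_{2d}\otimes R_{a+2d}\lra R_{a+4d},\qquad a:=(2p-3)d-4.$$
Since $a\ge d-4\ge1$, it is exact by Lemma~\ref{koszul}.
\end{proof}

\subsection{Integral classes}

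We now use the torus $\gamma$ to pass to integral coefficients.

\begin{theo}\label{integral}
The reduced class $\partial[Z]\in H^5(M_T,\cY_T)$ is zero.
\end{theo}

\begin{proof}
By~\eqref{leray}, this class lies in $H^1(T,\cH)$. If $T'\subset T$ is a dense open subset, the map $\pi_1(T')\to\pi_1(T)$ is surjective, hence $H^1(T,\cH)\to H^1(T',\cH)$ is injective. We may therefore shrink $T$ and assume that
\begin{itemize}
\item $T$ is affine, and is finite \'etale over a dense open subset $B^0\subset B$;
\item no fiber $Y_t$ is contained in $|Z|$;
\item the class of $Z$ in $H^4(\cY_T,\Q)$ vanishes (Proposition~\ref{rational}).
\end{itemize}

Set $U:=\cY_T\setminus|Z|$. In the exact sequence of mixed Hodge structures (\cite{del})
$$H^3(U,\Q)\lra H^4(\cY_T,U;\Q)\lra H^4(\cY_T,\Q),$$
the middle term is a sum of copies of $\Q(-2)$, one for each component of $|Z|$. By strictness for the weight filtration, the class of $Z$ in that term is the image of some
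$$u\in W_4H^3(U,\Q).$$
Represent the class of $Z$ by an integral singular cocycle $\zeta$ on $\cY_T$ that vanishes on~$U$. Then $\zeta$ is the coboundary of a rational cochain on $\cY_T$ whose restriction to $U$ represents $u$. Modulo $\Z$, this cochain is a cocycle. We obtain a class $\tau\in H^3(\cY_T,\Q/\Z)$ such that
\begin{equation}\label{tau}
\tau\vert_U=u\bmod\Z\qquad\text{and}\qquad\beta(\tau)=[Z],
\end{equation}
where $\beta$ is the Bockstein map. Since $\partial[Z]=\pm\beta(\partial\tau)$, it is enough to prove $\partial\tau=0$. Under~\eqref{leray}, the class $\partial\tau$ is the locally constant section
$$t\longmapsto\bigl(\tau_t\colon H_3(Y_t)\to\Q/\Z\bigr)$$
of $\cH\otimes\Q/\Z$ given by restricting $\tau$ to the fibers.

We apply the construction of Section~\ref{sec31} to $B^0$ and keep its notation.

\begin{lemm}\label{period}
For every point $t\in T$ above $b$, one has $\tau_t(\gamma)=0$.
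\end{lemm}

\begin{proof}
Pull back the finite \'etale cover $T\to B^0$ to the punctured disk $0<|s|<\varepsilon$ by the map $s\mapsto b_s$. The component through $t$ is a covering $\sigma\mapsto s=\sigma^e$, for some $e\ge1$. We get a holomorphic map $\sigma\mapsto t(\sigma)\in T$ above $\sigma\mapsto b_{\sigma^e}$, with $t=t(\sigma_0)$ for some root $\sigma_0$ of $\sigma^e=s_0$. Its coordinates are algebraic functions of $\sigma$, hence are meromorphic at $0$.

Using the function~\eqref{root}, define
\begin{align*}
\Omega&:=\{(x,\sigma)\in(\C^\times)^4\mid |x_1|,|x_2|,|x_3|\le1,\ |\sigma|^e<\varepsilon|x_1x_2x_3|^2\},\\
\Phi&\colon\Omega\lra\cY_T,\qquad(x,\sigma)\longmapsto(x,r(x,\sigma^e),t(\sigma)).
\end{align*}
The torus $\gamma\subset Y_t$ is the image by $\Phi$ of $\{|x_1|=|x_2|=|x_3|=1,\ \sigma=\sigma_0\}$. It suffices to prove $\Phi^*\tau=0$.

The set $\Omega$ is defined by convex conditions on $\log|x_i|$ and $\log|\sigma|$, so its inclusion in $(\C^\times)^4$ is a homotopy equivalence. Consider on $(\C^\times)^4$ the coordinates
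$$(w_1,w_2,w_3,w_4):=\bigl(x_1,x_2,x_3,\sigma/(x_1x_2x_3)^2\bigr).$$
One has $\sigma^e/(x_1x_2x_3)^2=w_4^e(w_1w_2w_3)^{2e-2}$. Therefore, $\Omega$ contains a small punctured polydisk $\{0<|w_i|<\eta\}$, and the coordinates of $\Phi$ are meromorphic on the full polydisk. The image of the punctured polydisk contains an open subset of some fiber of $\cY_T\to T$, hence meets $U$.

By Lemma~\ref{weights}, there is a monomial automorphism $\mu$ of $(\C^\times)^4$ that maps a smaller punctured polydisk $\Omega'$ into $\Omega$ and satisfies
$$\Phi(\mu(\Omega'))\subset U\qquad\text{and}\qquad(\Phi\circ\mu)^*u=0\ \text{ in }H^3(\Omega',\Q).$$
By~\eqref{tau}, we get $\mu^*\Phi^*\tau=0$. Since $\mu\colon\Omega'\to\Omega$ is a homotopy equivalence, this gives $\Phi^*\tau=0$.
\end{proof}

Fix $t\in T$ above $b$ and let $\gamma'\in H_3(Y_b)$ be obtained by transporting $\gamma$ along a loop in $B^0$. This loop lifts to a path in $T$ that ends at $t$ and starts at some point $t'$ above~$b$. By Lemma~\ref{period},
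$$\tau_t(\gamma')=\tau_{t'}(\gamma)=0.$$
Proposition~\ref{orbit} now implies $\tau_t=0$. Since $T$ is connected, we obtain $\partial\tau=0$.
\end{proof}

\section{Sums of five squares}\label{sec5}

\subsection{Real quadric bundles and their sections}

Let $X$ be a smooth real variety. A real subvariety of even codimension $c$ has an equivariant class in $H_G^{2c}(X)$, which lifts the usual class and is compatible with pullbacks (see \cite[Section~1]{bw}). The coefficients are untwisted because complex conjugation preserves the orientation of~$\C^c$.

\begin{prop}\label{nosection}
Let $T$ be a real variety \'etale over $B$. There do not exist real rational functions $g_1,\dots,g_5$ on $\A^3\times T$, all regular at some real point, such that
$$g_1^2+\dots+g_5^2=f_t(x).$$
\end{prop}

\begin{proof}
Assume that such functions exist and are regular at the real point $(\xi,t_0)$. After moving $\xi$, we may assume $f_{t_0}(\xi)\ne0$, so that $f_{t_0}(\xi)>0$. We replace $T$ with its component through $t_0$, which is geometrically connected. Consider the real varieties
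$$X:=\{y_1^2+\dots+y_5^2=f_t(x)\}\subset N:=\A^3\times\A^5\times T.$$
Over $\C$, the quadratic form $y_1^2+\dots+y_5^2$ can be written $z^2+u_1v_1+u_2v_2$. The pair $(N,X)$ is thus obtained from $(M_T,\cY_T)$ by applying twice the construction of Lemma~\ref{susp}. It follows that $X$ is smooth and, by Corollary~\ref{low} and Theorem~\ref{integral}, that
\begin{enumerate}
\item[(a)] $H^j(N,X)=0$ for all $j\le8$;
\item[(b)] every cycle of codimension 4 on $X$ has reduced class $0$ in $H^9(N,X)$.
\end{enumerate}

Let $Z\subset X$ be the closure of the graph of $(g_1,\dots,g_5)$. It is a real subvariety of codimension 4, with equivariant class $[Z]_G\in H^8_G(X)$. By (a) and the spectral sequence
$$H^i(G,H^j(N,X))\Longrightarrow H_G^{i+j}(N,X),$$
the forgetful map $H^9_G(N,X)\to H^9(N,X)$ is injective. By (b), the coboundary of $[Z]_G$ therefore vanishes. In other words, $[Z]_G$ is the restriction of a class in $H^8_G(N)$.

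Let $X_0$ be the fiber of $X\to\A^3\times T$ at $(\xi,t_0)$. It is a smooth affine quadric whose real locus is a sphere ${\bf S}\subset\R^5$, on which $G$ acts trivially. This sphere is contractible in $N(\R)$. Hence the restriction of $[Z]_G$ to ${\bf S}$ comes from $H^8(G,\Z)$.

On the other hand, $Z$ is a section of $X\to\A^3\times T$ over a neighborhood of $(\xi,t_0)$, so it meets $X_0$ transversely at a single point $y\in{\bf S}$. The restriction of $[Z]_G$ to $X_0$ is the equivariant class of $y$. Near $y$, the $G$-manifold $X_0(\C)$ is isomorphic to $\R^4\oplus\sqrt{-1}\,\R^4$, with ${\bf S}$ corresponding to the first summand. The Euler class modulo~2 of the second summand is $\omega^4$, where $H^\bullet(G,\Z/2\Z)=(\Z/2\Z)[\omega]$. The restriction of $[Z]_G$ to ${\bf S}$ is therefore, modulo 2, the nonzero element
$$[y]\otimes\omega^4\in H^4({\bf S},\Z/2\Z)\otimes H^4(G,\Z/2\Z).$$
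It does not come from $H^8(G,\Z/2\Z)$, which is a contradiction.
\end{proof}

\subsection{Polynomials that are not sums of five squares}

Our main result follows by spreading out.

\begin{theo}\label{main}
Let $f\in\R[x_1,x_2,x_3]$ be a polynomial of even degree $2d\ge10$ whose $\binom{2d+3}{3}$ coefficients are algebraically independent over $\Q$. Then $f$ is not a sum of five squares in $\R(x_1,x_2,x_3)$.
\end{theo}

\begin{proof}
Suppose $q^2f=q_1^2+\dots+q_5^2$, for real polynomials $q\ne0$ and $q_1,\dots,q_5$. Let $A\subset\R$ be the $\Q$-algebra generated by the coefficients of $f,q,q_1,\dots,q_5$. The morphism $\operatorname{Spec}(A)\to P_\Q$ defined by $f$ is dominant, by the hypothesis on the coefficients. After inverting a nonzero element of $A$, we may assume that it is smooth and takes its values in $B_\Q$.

The inclusion $A\subset\R$ defines a real point $t_0$ of $\operatorname{Spec}(A\otimes_\Q\R)$. By smoothness, there is a locally closed real subvariety $T$ through $t_0$ which is \'etale over $B$, and we may take it to be irreducible. The $q_i/q$ define rational functions on $\A^3\times T$ whose squares add up to $f_t(x)$. They are regular at $(\xi,t_0)$ for any $\xi\in\R^3$ such that $q(\xi)\ne0$. This contradicts Proposition~\ref{nosection}.
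\end{proof}

The cone of nonnegative polynomials has nonempty interior in $P(\R)$, and the theorem applies to all of its elements outside a countable union of hypersurfaces. Here is one of them.

\begin{coro}\label{explicit}
Let $m_1,\dots,m_{286}$ be the monomials of degree at most $10$ in $x_1,x_2,x_3$ and let $\ell_j$ be the $j$th prime number. The polynomial
$$f=1+x_1^{10}+x_2^{10}+x_3^{10}+\sum_{j=1}^{286}\exp\bigl(-6\sqrt{\ell_j}\bigr)\,m_j$$
is positive on $\R^3$ and is not a sum of five squares in $\R(x_1,x_2,x_3)$.
\end{coro}

\begin{proof}
On $\R^3$, one has $|m_j|\le1+x_1^{10}+x_2^{10}+x_3^{10}$. Since $286\exp(-6)<1$, the polynomial $f$ is positive. The algebraic numbers $-6\sqrt{\ell_j}$ are linearly independent over~$\Q$. By the Lindemann--Weierstrass theorem, their exponentials are algebraically independent, hence so are the coefficients of $f$.
\end{proof}

\begin{coro}\label{pyth}
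The Pythagoras number of $\R(x_1,x_2,x_3)$ is at least $6$. More generally, one has $p_n\ge n+3$ for all $n\ge3$.
\end{coro}

\begin{proof}
The polynomial of Corollary~\ref{explicit} is a sum of squares by Artin's theorem, so $p_3\ge6$. Cassels' theorem (\cite{cas}, \cite[Chapter~1]{pfb}) states that if an element $a$ of a formally real field $K$ is not a sum of $m$ squares in $K$, then $a+y^2$ is not a sum of $m+1$ squares in $K(y)$. The second statement follows by induction on $n$.
\end{proof}

\begin{rema}
Theorem~\ref{main} remains true over any real closed field. Indeed, the localized algebra $A$ in its proof is then a finitely generated subalgebra of that field. After inverting a nonzero coefficient of $q$, it still admits a morphism to $\R$ by Tarski's transfer principle, and any such morphism can serve as the point $t_0$.
\end{rema}

\begin{rema}
Transcendental coefficients are essential to our argument, because the cycle has to deform with $f$ in all directions. We do not know an example with rational coefficients. The argument also says nothing in degree 8, where the double solids are Calabi--Yau threefolds and the integer $a$ in the proof of Proposition~\ref{rational} can be $0$.
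\end{rema}

\appendix

\section{Tori and the weight filtration}\label{appA}

Let $U$ be a smooth quasi-projective complex variety and let $\overline U$ be a smooth projective compactification whose boundary $D$ has simple normal crossings. By the definition of the weight filtration (\cite{del}), a class in $W_{3+k}H^3(U,\C)$ is represented by a closed form which, locally on $\overline U$, is a sum of products of a smooth form and of at most $k$ forms $dz_j/z_j$, where the $z_j$ are local equations of components of $D$.

A {\em punctured polydisk} is a set $\{w\in\C^m\mid 0<|w_i|<\eta\text{ for all }i\}$.

\begin{lemm}\label{weights}
Let $U$ be a dense open subset of a smooth affine variety $V$. Let $\Phi$ be a holomorphic map from a punctured polydisk to $V$ whose coordinates are meromorphic on the full polydisk and whose image meets $U$. There are a monomial automorphism $\mu$ of $(\C^\times)^m$ and a punctured polydisk $\Omega'$ such that $\Phi\circ\mu$ is defined on~$\Omega'$, maps it into $U$, and induces the zero map on $W_5H^3(U,\Q)$.
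\end{lemm}

\begin{proof}
Embed $\overline U$ in a projective space. Viewed as a meromorphic map to $\overline U$, the map $\Phi$ has homogeneous coordinates $\phi_0,\dots,\phi_l$ which are convergent power series in $w$. Choose a regular function on $V$ that vanishes on $V\setminus U$ but not on the whole image of $\Phi$. Its pullback, multiplied by a suitable monomial, is a nonzero convergent power series $\psi$.

For a positive integer $K$, let $\mu$ be the monomial automorphism given by
$$w_i=v_iv_{i+1}^Kv_{i+2}^{K^2}\cdots v_m^{K^{m-i}}.$$
If $\alpha$ precedes $\alpha'$ in the lexicographic order, then $\mu^*w^\alpha$ strictly divides $\mu^*w^{\alpha'}$ for all large $K$. A power series has only finitely many monomials that are minimal for divisibility. Hence, for large $K$, the pullbacks of $\psi$ and of the nonzero $\phi_j$ are products of a monomial and a unit, and these monomials are totally ordered by divisibility.

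It follows that $\Phi\circ\mu$ maps a small punctured polydisk $\Omega'$ into $U$ and extends to a holomorphic map from the full polydisk to $\overline U$. We may assume that its image lies in one coordinate chart. Local equations of the components of $D$ do not vanish on the image of $\Omega'$, so they pull back to products of a monomial and a unit.

The pullback of a class in $W_5H^3(U,\Q)$ is thus represented by a closed form which is a sum of products of a smooth form on the polydisk and of at most two forms $dv_i/v_i$. Its integral over a torus $|v_i|=|v_j|=|v_k|=\rho$, the other coordinates being fixed, is $O(\rho)$ as $\rho\to0$. This integral does not depend on $\rho$, so it is zero. These tori generate $H_3(\Omega')$.
\end{proof}

\section{A Koszul complex of the Jacobian ring}\label{appB}

The following is a form of the symmetrizer lemma of Donagi and Green (\cite{dg}). Let $S$ be a graded polynomial ring over $\C$, let $F\in S_e$, let $J$ be the ideal generated by the partial derivatives of $F$, and set $R:=S/J$.

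\begin{lemm}\label{koszul}
For all $a\ge1$, the Koszul complex
$$\textstyle\bigwedge^2S_e\otimes R_a\lra S_e\otimes R_{a+e}\lra R_{a+2e}$$
is exact in the middle.
\end{lemm}

\begin{proof}
The ideal $J$ is generated in degree $e-1$, so $S_e\otimes J_{a+e}\to J_{a+2e}$ is surjective. Any element of the kernel of the second map therefore lifts to the kernel of $S_e\otimes S_{a+e}\to S_{a+2e}$, and it is enough to treat the complex with $S$ in place of $R$.

That kernel is spanned by the elements $m_1\otimes(m/m_1)-m_2\otimes(m/m_2)$, where $m$ is a monomial of degree $a+2e$ and $m_1,m_2$ are monomials of degree $e$ that divide~$m$. Such an element is in the image of the first map when $m_1m_2$ divides $m$. Write $m$ as a product of $a+2e$ variables. Since $a\ge1$, any two $e$-element subsets of the set of factors can be joined by a chain of $e$-element subsets in which consecutive terms are disjoint: two subsets that differ by one element are both disjoint from a third. The general case follows by summing along such a chain.
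\end{proof}

\end{document}
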